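\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\p}{\mathfrak p}
\newcommand{\s}{\mathfrak s}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Nc}{\mathcal N}
\newcommand{\dd}{\mathbf d}
\newcommand{\up}{\mathsf U}
\newcommand{\dn}{\mathsf D}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sg}{sg}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[{$[Q,R]=0$ beyond the tempered case}]{Quantization commutes with reduction beyond the tempered case: the cohomological representations of $U(p,q)$}
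\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the branching law from $U(p+1,q)$ to $U(p,q)$ for all unitary representations with regular integral infinitesimal character. These representations are attached to elliptic coadjoint orbits, which may be singular, and their multiplicities obey Kirillov's rule. We also prove that every relevant pair of Arthur parameters of good parity, in the sense of Gan--Gross--Prasad, carries a non-zero invariant functional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kirillov's orbit method comes with a rule for restrictions. Let $G'\subset G$ be Lie groups, let $\pr$ be the projection between the duals of their Lie algebras, and let $\pi,\sigma$ be representations attached to coadjoint orbits $\Oc,\Oc'$. The multiplicity of $\sigma$ in $\pi$ should then be obtained by quantizing the reduced space
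\begin{equation}\label{eq:red}
\big(\Oc\cap\pr^{-1}(\Oc')\big)/G'.
\end{equation}

For compact groups this is a theorem \cite{GS,MS}. For real reductive groups, Paradan proved it for holomorphic discrete series \cite{Pa15}, and later for discrete series with a proper moment map \cite{Pa19}. In these results the groups act properly on the orbits and the representations are tempered.

Consider the pair $G=U(p+1,q)$, $G'=U(p,q)$. Its multiplicities are at most one \cite{SZ}. The tempered case is the local Gan--Gross--Prasad conjecture, proved by He for discrete series \cite{He} and by Beuzart-Plessis and Xue in general \cite{BP,Xue}; see \cite{NV} for the corresponding orbits. Outside the tempered dual, Gan, Gross and Prasad predict that branching is governed by a condition on Arthur parameters, called \emph{relevance} \cite{GGP}. This is known for general linear groups: see \cite{Chan} over $p$-adic fields, and the work of Boisseau and Chen--Chen quoted in \cite{WZ} over the reals. For real unitary and orthogonal groups, the results we know of concern particular families. Examples are discretely decomposable restrictions \cite{Ko94}, orthogonal groups of rank one \cite{KS18}, and discrete series of some symmetric spaces \cite{KS25}.

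In this article we solve the branching problem for all \emph{cohomological} representations of $G$ and $G'$, that is, all irreducible unitary representations with regular integral infinitesimal character. They are attached to elliptic orbits whose stabilizers need not be compact. Neither the actions nor the moment maps are assumed to be proper.

Here are the main results, in the order of the text. For Harish-Chandra modules $\pi,\sigma$ of $G,G'$ we write
$$m(\pi,\sigma)=\dim\Hom_{\g',K'}(\pi,\sigma).$$
The following auxiliary fact, proved in the Appendix, allows us to argue algebraically.

\medskip
{\bf Lemma A.} \emph{If $\pi$ and $\sigma$ are irreducible, then $m(\pi,\sigma)=\dim\Hom_{G'}(\pi^\infty,\sigma^\infty)$. In particular $m(\pi,\sigma)\le1$, by \cite{SZ}.}
\medskip

In Section \ref{sec:orbits} we compute the spaces \eqref{eq:red} for our orbits. Each of them is empty or a point, and the isotropy group $S$ of that point is a product of unitary groups. In Section \ref{sec:QR} we turn to the representations. A cohomological representation may be attached to several orbits, because compact factors of the stabilizer can be merged or cut.

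\medskip
{\bf Theorem B.} \emph{Let $\pi$ and $\sigma$ be cohomological representations of $G$ and $G'$. If there are orbits $\Oc,\Oc'$ attached to $\pi,\sigma$ such that $\Oc'\subset\pr(\Oc)$, then $m(\pi,\sigma)=1$. Otherwise $m(\pi,\sigma)=0$.}
\medskip

Theorem \ref{theo:explicit} states this as a combinatorial test. It contains He's theorem. The isotropy group reappears in the higher Ext groups.

\medskip
{\bf Theorem C.} \emph{If $\Oc'\subset\pr(\Oc)$, then $\Ext^\bullet_{\g',K'}(\pi,\sigma)\simeq H^\bullet(\s,S\cap K';\C)$. This is the cohomology of the compact dual of the symmetric space of $S$, a product of Grassmannians.}
\medskip

The existence statement extends to singular infinitesimal characters.

\medskip
{\bf Theorem D.} \emph{Let $(\psi,\psi')$ be a relevant pair of Arthur parameters of good parity, of dimensions $n+1$ and $n$. There are a signature $(p,q)$ and representations $\pi$ of $U(p+1,q)$ and $\sigma$ of $U(p,q)$, in the Arthur packets of $\psi$ and $\psi'$, such that $\Hom_{G'}(\pi^\infty,\sigma^\infty)\neq0$. They can be taken cohomologically induced from quasi-split Levi subgroups.}
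\medskip

When the infinitesimal characters are regular, we find all the distinguished members of a relevant pair of packets (Corollary \ref{coro:AJ}). In the singular case we prove no converse to Theorem D. We do not treat parameters of bad parity, nor do we compare our signs with root numbers. Our multiplicities count quotients of $\pi^\infty$; these need not be Hilbert summands.

The proof has two parts. The first is an exact identity for the behaviour of multiplicities under translation functors. It extends the stability results of Kobayashi--Speh and Harris--Kobayashi--Speh \cite{KS25,HKS} (see also \cite{Ko26}), and the idea of using the Casimir operator on $\pi\otimes\C^{n+1}$ comes from there. The identity forces the parameters into clusters, and lets us move the clusters far apart. The second part, in Section \ref{sec:GIT}, computes the multiplicity for distant clusters by geometric invariant theory, in the spirit of \cite{GS,Te}. Its linear algebra is modelled on King's stability for quivers \cite{King}.

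\bigskip
{\bf Notations.} Let $V=V'\oplus\C e$ be an orthogonal sum of Hermitian spaces, where $V'$ has signature $(p,q)$ and $\langle e,e\rangle=1$. Put $n=p+q$, $G=U(V)$, $G'=U(V')$ and $e^*=\langle\cdot,e\rangle$. The compression of $X\in\End V$ to $V'$ is denoted $X'$.

Fix a unitary involution $\theta$ whose eigenspaces $V^+\ni e$ and $V^-$ are positive and negative definite. We write $\g=\End V=\kk\oplus\p$ for the even and odd parts, and $K=GL(V^+)\times GL(V^-)$. The symbols $\g',\kk',\p',K'$ refer to $V'$. For a graded or Hermitian space $W$ we put $\sg W=\dim W^+-\dim W^-$. Sums such as $\sum_{j<i}a_j$ are abbreviated $a_{<i}$.

\section{Elliptic orbits of unitary groups}\label{sec:orbits}

\subsection{Data and clusters}

A \emph{segment} is a set $\{x,x+1,\dots,y\}$, and its \emph{centre} is $(x+y)/2$. A \emph{block} for $G$ is a segment $I\subset\frac n2+\Z$ with an integer $s$ such that $|s|\le|I|$ and $s\equiv|I|$ mod $2$. It is \emph{definite} if $s=\pm|I|$.

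A \emph{datum} for $G$ is a sequence $\dd$ of blocks $(I_i,s_i)$, with cardinalities $a_i$ and weakly increasing centres $c_i$, such that $\sum a_i=n+1$ and $\sum s_i=\sg V$. It is \emph{regular} if the $I_i$ are disjoint. A datum $\dd'$ for $G'$ is defined likewise. Its blocks $(J_i,s_i')$ satisfy $J_i\subset\frac{n-1}2+\Z$, and have cardinalities $b_i$ and centres $c_i'$.

\begin{defi}
A \emph{clustering} of $(\dd,\dd')$ is obtained by inserting empty blocks, so that both data are indexed by $1,\dots,r$ and each pair $(I_i,J_i)$ is either
\begin{itemize}
\item \emph{nested}: $|a_i-b_i|=1$ and $c_i=c_i'$, or
\item \emph{staggered}: $a_i=b_i\ge2$ and $c_i-c_i'=\pm\half$.
\end{itemize}
An empty block receives the centre of its partner, and we require $c_1\le\dots\le c_r$. For $0\le t\le r$ we put
$$h_t=\sum_{i\le t}(a_i-b_i),\qquad \eta_t=\sum_{i\le t}(s_i-s_i').$$
The data \emph{match} if they have a clustering in which every cluster is nested and every $\eta_t$ lies in $\{0,1\}$.
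\end{defi}

Note that $\eta_t\equiv h_t$ mod $2$. For matching data, therefore, $\eta_{i-1}+\eta_i=1$. For regular data the sets $I_i\cup J_i$ are disjoint intervals of $\half\Z$, arranged in increasing order.

\subsection{The reduced spaces}

We identify the dual of the Lie algebra of $G$ with the space of self-adjoint endomorphisms of $V$, so that $\pr(X)=X'$. A regular datum defines an elliptic orbit $\Oc(\dd)$. It consists of the diagonalizable $X$ whose $c_i$-eigenspace has dimension $a_i$ and $\sg$ equal to $s_i$.

\begin{prop}\label{prop:orbits}
Let $\dd,\dd'$ be regular. Then $\Oc(\dd')\subset\pr\Oc(\dd)$ if and only if the data match. In that case \eqref{eq:red} is a point. Its isotropy group is $S=\prod U(W_i)$, where $W_i$ has the dimension and signature of the smaller block of the $i$-th cluster.
\end{prop}

\begin{proof}
Let $X\in\Oc(\dd)$ and $X'\in\Oc(\dd')$ have eigenspaces $V_c,V_c'$ of dimensions $a_c,b_c$. Write $Xe=v+\delta e$ with $v\in V'$, and decompose $e=\sum e_c$ and $v=\sum v_c$ along these eigenspaces. The function $R(u)=\prod_c(u-c)^{b_c-a_c}$ satisfies
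\begin{equation}\label{eq:R}
R(u)=\sum_c\frac{\langle e_c,e_c\rangle}{u-c},\qquad
\frac1{R(u)}=u-\delta-\sum_c\frac{\langle v_c,v_c\rangle}{u-c}.
\end{equation}
Hence $|a_c-b_c|\le1$. Segments of the two lattices with the same centre have cardinalities of different parities. So the eigenvalues define a nested clustering, and the number of clusters is odd.

Let $c$ be the centre of the $i$-th cluster. If $a_c=b_c+1$, the residue $\langle e_c,e_c\rangle$ has sign $(-1)^{i-1}$. The space $V_c\cap e^\perp$ is contained in $V_c'$, so $V_c=V_c'\oplus\C e_c$ and $v_c=0$. If $b_c=a_c+1$, we find in the same way that $V_c'=V_c\oplus\C v_c$ and that $\langle v_c,v_c\rangle$ has sign $(-1)^i$. In both cases $s_i-s_i'=(-1)^{i-1}$, so the data match.

Conversely, suppose the data match and fix $X'\in\Oc(\dd')$. We can choose $\delta$, and vectors $v_c\in V_c'$ for $b_c>a_c$, so that the second formula in \eqref{eq:R} holds. The resulting $X$ has simple real eigenvalues on the span of $e$ and the $v_c$, and it equals $X'$ on the orthogonal of this span. The computation of signs above gives $X\in\Oc(\dd)$. By Witt's theorem the stabilizer of $X'$ acts transitively on the possible families $(v_c)$, with isotropy group $\prod U(V_c\cap V_c')$.
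\end{proof}

\section{Quantization commutes with reduction}\label{sec:QR}

\subsection{Cohomologically induced representations}\label{sec:Aq}

Let $\dd$ be a datum. Let $\mathcal P$ be the variety of flags $0=F_0\subset\dots\subset F_r=V$ whose quotients $V_i=F_i/F_{i-1}$ have dimension $a_i$. The $\theta$-stable flags with $\sg V_i=s_i$ form a closed $K$-orbit $Q$. We define a $(\g,K)$-module by local cohomology:
$$\pi(\dd)=H_Q^{\operatorname{codim}Q}(\mathcal P,\mathcal L),\qquad
\mathcal L=\bigotimes_i(\det V_i)^{c_i-\frac12(a_{<i}-a_{>i})}.$$
We use the following known facts.

\smallskip
$\bullet$ The module $\pi(\dd)$ is the module $A_{\mathfrak q}(\lambda)$ in the weakly fair range, with Levi subgroup $\prod U(V_i)$ \cite{HMSW,KV}. It is unitary, and irreducible or zero \cite{KV,Tr}. Its infinitesimal character is the multiset union of the $I_i$. Its contragredient corresponds to the blocks $(-I_i,s_i)$ in reverse order.

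$\bullet$ If $\dd$ is regular, then $\pi(\dd)\ne0$, and we say that $\Oc(\dd)$ is \emph{attached} to $\pi(\dd)$. Every cohomological representation is of this form \cite{Sa}.

$\bullet$ For regular $\dd$, let $\widetilde Q$ be the preimage of $Q$ in the full flag variety. Then $\pi(\dd)$ is the module of sections of the simple $\mathcal D$-module attached to $\widetilde Q$ and to the infinitesimal character. Translation within the dominant chamber changes only the line bundle. Translation onto a simple wall kills $\pi(\dd)$ exactly when $\widetilde Q$ is a union of fibres of the corresponding $\mathbb P^1$-fibration \cite{BB,KV}.
\smallskip

For two consecutive entries in different blocks, $\widetilde Q$ is a union of such fibres if and only if both blocks are definite of the same sign. Indeed, a generic hyperplane of the lower block and a generic line of the upper one must be $\theta$-stable, and $\theta$ must be scalar on the plane between them.

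Merging two definite blocks of the same sign whose union is a segment does not change $\widetilde Q$, hence does not change $\pi(\dd)$. A regular datum in which no such merging is possible is called \emph{reduced}. Each cohomological representation has a unique reduced datum. Its other regular data are obtained by cutting definite blocks.

\subsection{Translation of multiplicities}

Let $\pi,\sigma$ be Harish-Chandra modules with generalized infinitesimal characters $\lambda,\mu$, viewed as multisets. Let $l(a),l'(a)$ be the multiplicities of $a$ in $\lambda,\mu$. We write $\up_a\pi$ for the summand of $\pi\otimes V$ in which one entry $a$ has become $a+1$, and $\dn_a\pi$ for the summand of $\pi\otimes V^*$ in which it has become $a-1$. They vanish if $a\notin\lambda$. The functors $\up_a$ and $\dn_{a+1}$ are adjoint on both sides. We use the same notation for $\sigma$.

The numbers $m_j(\pi,\sigma)=\dim\Ext^j_{\g',K'}(\pi,\sigma)$ are finite \cite{Li}, and $m_0=m$.

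\begin{lem}\label{lem:identity}
For all $a$ and $j$ we have
\begin{align}
m_j(\up_a\pi,\sigma)-m_j(\pi,\dn_{a+1/2}\,\sigma)&=\big(l(a)-l'(a+\half)\big)\,m_j(\pi,\sigma),\label{eq:up}\\
m_j(\dn_a\pi,\sigma)-m_j(\pi,\up_{a-1/2}\,\sigma)&=\big(l(a)-l'(a-\half)\big)\,m_j(\pi,\sigma).\label{eq:down}
\end{align}
\end{lem}

\begin{proof}
Consider the operator $x=\frac n2+\sum E_{\alpha\beta}\otimes E_{\beta\alpha}$ on $\pi\otimes V$, and its compression $x'$ to $\pi\otimes V'$. We have
$$M:=\Ext^j(\pi\otimes V,\sigma)=M'\oplus M_0,\qquad M'=\Ext^j(\pi,\sigma\otimes V'^*),\quad M_0=\Ext^j(\pi,\sigma).$$
Express $x$ and $x'$ through the Casimir operators of $\g$ and $\g'$. One finds that the generalized $a$-eigenspace of $x$ in $M$ is $\Ext^j(\up_a\pi,\sigma)$, and that of $x'$ in $M'$ is $\Ext^j(\pi,\dn_{a+1/2}\,\sigma)$. Jacobi's formula for the minors of an inverse gives
\begin{equation}\label{eq:jacobi}
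\frac{\det(u-x'\,|\,M')}{\det(u-x\,|\,M)}=\det\big(\mathcal R(u)\,|\,M_0\big),
\end{equation}
where $\mathcal R(u)=e^*(u-x)^{-1}e\in U(\g)^{G'}[[u^{-1}]]$.

We now recall why
$$\mathcal R(u)=\prod_{b\in\mu}(u-b+\half)\Big/\prod_{a\in\lambda}(u-a),$$
where the right side is read as a series with coefficients in $Z(\g)Z(\g')$. It suffices to check this on an irreducible $\g'$-submodule $\sigma$ of an irreducible finite-dimensional $\pi$, with $j=0$. There $M_0$ is a line. By the rules of Pieri and Weyl, the eigenvalues of $x$ are the $a\in\lambda$ with $a+\half\notin\mu$. Those of $x'$ are the $a\notin\lambda$ with $a+\half\in\mu$. All are simple, so \eqref{eq:jacobi} gives the formula.

Comparing the orders of vanishing at $u=a$ in \eqref{eq:jacobi} yields \eqref{eq:up}. Twisting by the automorphism $X\mapsto-X^t$ yields \eqref{eq:down}.
\end{proof}

Given a clustering of $(\dd,\dd')$, let $\dd_k,\dd_k'$ be the data obtained by adding $ki$ to the $i$-th cluster, for every $i$.

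\begin{coro}\label{coro:spread}
If $\dd,\dd'$ are regular, then $m_j(\pi(\dd_k),\pi(\dd_k'))$ does not depend on $k\ge0$.
\end{coro}

\begin{proof}
It is enough to raise by $1$ all the entries of $\lambda\cup\mu$ above a given level. We raise them one at a time, starting from the top. When an entry $a$ is raised, the positions $a+\half$ and $a+1$ are empty. So the translation stays in the dominant chamber, and \eqref{eq:up} or \eqref{eq:down} shows that $m_j$ is unchanged.
\end{proof}

\begin{prop}\label{prop:cluster}
Let $\dd,\dd'$ be reduced, with $\pi=\pi(\dd)$ and $\sigma=\pi(\dd')$. If $m(\pi,\sigma)\neq0$, then $(\dd,\dd')$ has a clustering.
\end{prop}

\begin{proof}
By Section \ref{sec:Aq}, two entries $a,a+1$ of $\lambda$ lie in the same segment if and only if $\up_a\pi=0$, if and only if $\dn_{a+1}\pi=0$. The same holds for $\sigma$. Formula \eqref{eq:up} gives two vanishing statements, for arbitrary modules $\pi_1,\sigma_1$ with generalized infinitesimal characters:
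\begin{itemize}
\item[(i)] if $a,a+1$ lie in one segment of $\dd$ and $a+\half$ is not an entry of $\sigma_1$, then $m(\pi,\sigma_1)=0$;
\item[(ii)] if $b-1,b$ lie in one segment of $\dd'$ and $b-\half$ is not an entry of $\pi_1$, then $m(\pi_1,\sigma)=0$.
\end{itemize}
For a segment $I$, let $I^\circ$ be the set of midpoints of its consecutive elements. Then $I^\circ\subset\mu$ for every segment $I$ of $\dd$, and $J^\circ\subset\lambda$ for every segment $J$ of $\dd'$.

Let $a-1,a,a+1\in I$, and suppose that $\sigma_1=\dn_{a+1/2}\,\sigma$ is non-zero. By (i), $m(\pi,\sigma_1)=0$. Since $\dn_a\pi=0$, formula \eqref{eq:down} gives $m(\pi,\up_{a-1/2}\,\sigma_1)=0$. But $\sigma$ embeds in $\up_{a-1/2}\,\sigma_1$ by adjunction, a contradiction. Hence $I^\circ$ lies in a single segment of $\dd'$.

Similarly, let $b-1,b,b+1\in J$, and suppose that $\pi_1=\up_{b-1/2}\,\pi$ is non-zero. Then (ii) and \eqref{eq:down} give $m(\dn_{b+1/2}\,\pi_1,\sigma)=0$. This is impossible because $\pi$ is a quotient of $\dn_{b+1/2}\,\pi_1$. Hence $J^\circ$ lies in a single segment of $\dd$.

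Suppose $|I|\ge2$ and $I^\circ\subset J$. Either $J$ is the single point $I^\circ$, or $J^\circ$ meets $I$ and then $J^\circ\subset I$. So $(I,J)$ is nested or staggered. The same holds with the roles exchanged, and no segment belongs to two such pairs. The remaining segments are single points, which we pair with empty blocks.
\end{proof}

\subsection{The branching law}

The next result is proved in Section \ref{sec:proofkey}.

\begin{theo}\label{theo:key}
Let $\dd,\dd'$ be regular data with a clustering, and let $\pi=\pi(\dd)$, $\sigma=\pi(\dd')$.

$\bullet$ If $m(\pi,\sigma)\neq0$, then
\begin{itemize}
\item[{\bf S1}] $\eta_t\in\{0,1\}$ for all $t$;
\item[{\bf S2}] in each staggered cluster both blocks are definite, of sign $2(c_i'-c_i)(-1)^{\eta_{i-1}}$.
\end{itemize}

$\bullet$ If the data match, then $m_j(\pi,\sigma)=\dim H^j(\s,S\cap K';\C)$ for all $j$.
\end{theo}

The second point and Proposition \ref{prop:orbits} give Theorem C. Together with the following statement, that proposition also gives Theorem B.

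\begin{theo}\label{theo:explicit}
Let $\pi,\sigma$ be cohomological representations. The following are equivalent:
\begin{itemize}
\item[a)] $m(\pi,\sigma)\ne0$;
\item[b)] the reduced data of $\pi,\sigma$ have a clustering that satisfies {\bf S1} and {\bf S2};
\item[c)] $\pi=\pi(\dd)$ and $\sigma=\pi(\dd')$ for some matching regular data.
\end{itemize}
\end{theo}

\begin{proof}
Proposition \ref{prop:cluster} and Theorem \ref{theo:key} give $a)\Rightarrow b)$ and $c)\Rightarrow a)$. Assume $b)$, and cut the blocks of every staggered cluster into single points. These blocks are definite, so the representations do not change. The sign in {\bf S2} is the one for which $\eta$ alternates between $0$ and $1$ along the new clusters. So the new data match.
\end{proof}

\begin{exam}
The trivial representation of $U(1,2)$ restricts to the trivial representation $\sigma$ of $U(0,2)$. Two orbits are attached to $\sigma$, a sphere and a point. Only the point lies in $\pr(\{0\})$. So the choice of orbits in Theorem B is needed.
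\end{exam}

\subsection{Arthur packets}

An Arthur parameter of good parity for $G$ restricts on $\C^\times\times SL_2(\C)$ to
$$\psi=\bigoplus_i(z/\bar z)^{c_i}\boxtimes\operatorname{Sym}^{a_i-1}.$$
Here $c_i,a_i$ are the centres and cardinalities of segments $I_i\subset\frac n2+\Z$. Its packet consists of the non-zero modules $\pi(\dd)$ obtained by varying the $s_i$ \cite{AJ,MR}.

The relevance of $(\psi,\psi')$ in the sense of \cite{GGP} means that the segments can be grouped into nested clusters. Clusters with equal centres can be ordered by $a_i+b_i$, in either direction. Both $a_i$ and $b_i$ then vary monotonically, so the convention for ties plays no role below.

\begin{coro}\label{coro:AJ}
Let $(\psi,\psi')$ be relevant, with regular infinitesimal characters. A pair of members of the packets has multiplicity one if and only if {\bf S1} holds. Over all signatures $(p,q)$ there are exactly $\prod_i(\min(a_i,b_i)+1)$ such pairs.
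\end{coro}

\begin{proof}
Apply Theorem \ref{theo:key}. In each cluster the signature of the smaller block is arbitrary, and {\bf S1} determines that of the larger one.
\end{proof}

The next theorem is proved in Section \ref{sec:proofsing}.

\begin{theo}\label{theo:singular}
Let $\dd,\dd'$ be matching data, not necessarily regular. Suppose that
\begin{equation}\label{eq:gap}
|s_t+s_{t+1}|\le2(c_{t+1}-c_t)\quad\text{for }1\le t<r.
\end{equation}
Then $\pi(\dd)$ and $\pi(\dd')$ are non-zero, and $m(\pi(\dd),\pi(\dd'))=1$.
\end{theo}

\begin{proof}[Proof of Theorem D]
In each cluster one block has even cardinality. We give it the value $s=0$, and we choose the value $\pm1$ on the other block so that {\bf S1} holds. The Levi subgroups are then quasi-split.

Since $\eta_{t+1}=\eta_{t-1}$, we have $s_t+s_{t+1}=s_t'+s_{t+1}'$. One of $s_t,s_t'$ is zero, so this sum has absolute value at most $1$. It has the parity of $a_t+a_{t+1}$, which is that of the non-negative integer $2(c_{t+1}-c_t)$. Hence \eqref{eq:gap} holds, and we conclude by Theorem \ref{theo:singular} and Lemma A.
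\end{proof}

\section{Semistable points}\label{sec:GIT}

In this section $\dd,\dd'$ are data with a clustering. They are not assumed to be regular, but $\dd_k,\dd_k'$ are regular for large $k$. We put $\Pi_k=\pi(\dd_k)\otimes\pi(\dd_k')^\vee$.

\subsection{The graded complex}

The contragredient $\pi(\dd')^\vee$ is realized on flags $V'=F'^0\supset\dots\supset F'^r=0$, with $V_i'=F'^{i-1}/F'^i$ of dimension $b_i$. So $\Pi_k$ is the local cohomology of a line bundle along a closed orbit $Q\times Q'\subset\mathcal P\times\mathcal P'$. Passing from $k$ to $k+1$ tensors this line bundle with the ample bundle
$$A=\bigotimes_i(\det V_i)^i\otimes(\det V_i')^{-i}.$$

The conormal bundle $Z$ of $Q\times Q'$ consists of the quadruples $(F,F',X,Y)$ such that $X\in\p$, $Y\in\p'$, $XF_i\subset F_{i-1}$ and $YF'^{i-1}\subset F'^i$. It is projective over $\p\times\p'$. Let $Z_0$ be the scheme of zeros of the moment map
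$$\Phi:Z\to\p',\qquad\Phi=X'+Y.$$

We filter $\Pi_k$ by the order of the poles. Then $\gr\Pi_k\subset\Gamma(Z,\LL\otimes A^k)$, and the lowest piece is $\Gamma(Q\times Q',\LL\otimes A^k)$. Here $\LL$ is the line bundle that defines $\Pi_0$, tensored with the determinant of the normal bundle. The tangent bundle of $\mathcal P\times\mathcal P'$ has a filtration with graded module
\begin{equation}\label{eq:tangent}
\bigoplus_{i<j}\Hom(V_i,V_j)\oplus\bigoplus_{i>j}\Hom(V_i',V_j').
\end{equation}
The even part of \eqref{eq:tangent} is tangent to $Q\times Q'$, and the odd part is normal. It follows that
\begin{equation}\label{eq:L}
\LL=\bigotimes_{i,\pm}(\det V_i^\pm)^{e_i^\pm}\otimes(\det V_i'^\pm)^{-e_i'^\pm},\qquad e_i^\pm=c_i\mp\half(s_{<i}-s_{>i}),
\end{equation}
where $e_i'^\pm$ is given by the same formula with primes. In particular
\begin{equation}\label{eq:diff}
e_i^\pm-e_i'^\pm=c_i-c_i'\mp\half(\eta_{i-1}+\eta_i-1).
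\end{equation}

The group $\Ext^j_{\g',K'}(\pi(\dd_k),\pi(\dd_k'))$ is dual to the $j$-th homology of the complex $C_\bullet=(\wedge^\bullet\p'\otimes\Pi_k)^{K'}$. This complex is filtered, and the differential of $\gr C$ is the Koszul differential of $\Phi$. Let $\mathcal H_j$ be the Koszul homology sheaves of $\Phi$, so that $\mathcal H_0=\Oc_{Z_0}$. Let $Z^{ss}$ be the semistable locus for $K'$ and $A$, and put $Z_0^{ss}=Z_0\cap Z^{ss}$.

\begin{lem}\label{lem:gr}
For large $k$ we have $H_j(\gr C)=\Gamma(Z^{ss},\mathcal H_j\otimes\LL\otimes A^k)^{K'}$.
\end{lem}

\begin{proof}
Serre's vanishing theorem gives $\gr\Pi_k=\Gamma(Z,\LL\otimes A^k)$, and then the stated formula with $Z$ in place of $Z^{ss}$. The module $\bigoplus_k\Gamma(Z,\mathcal H_j\otimes\LL\otimes A^k)^{K'}$ is finitely generated over $\bigoplus_k\Gamma(Z,A^k)^{K'}$. In large degrees it therefore agrees with the sections of the associated sheaves on the Proj of this ring. These are the invariant sections over $Z^{ss}$.
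\end{proof}

The filtration is exhaustive and bounded below, so there is a convergent spectral sequence from $H_\bullet(\gr C)$ to $H_\bullet(C)$.

\subsection{Closed orbits}

A point of $Z_0$ is a triple $z=(F,F',X)$, since $Y=-X'$. A \emph{subobject} of $z$ is a subspace $W$, stable under $\theta$ and $X$, such that $W\subset V'$ or $e\in W$. Using the induced flags, we put
$$\deg W=\sum_i i\,\big(\dim\gr_i^FW-\dim\gr_i^{F'}(W\cap V')\big).$$
The degree of a quotient is defined with the quotient flags, so that $\deg$ is additive. Let $d(W)=\deg W$ if $W\subset V'$, and $d(W)=-\deg(V/W)$ if $e\in W$. We call $z$ \emph{stable} if $d(W)>0$ for every subobject $W\neq0,V$.

We call $z$ \emph{split} if there is a decomposition
$$V=U\oplus W_1\oplus\dots\oplus W_r,$$
compatible with $\theta$, $X$ and the flags, with the following properties. The summand $U$ contains $e$ and is stable. Each $W_i$ lies in $V'$, is killed by $X$, and is concentrated in degree $i$ for both flags.

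\begin{lem}\label{lem:split}
A point $z$ whose orbit is closed in $Z_0^{ss}$ is split.
\end{lem}

\begin{proof}
Let $W$ be a subobject. Choose a $\theta$-stable complement, containing $e$ if $W\subset V'$, and contained in $V'$ otherwise. Take the one-parameter subgroup of $K'$ with weights $(1,0)$, respectively $(0,-1)$, on $W$ and this complement. It moves $z$ to the limit $W\oplus V/W$, and it acts on the fibre of $A$ there with weight $d(W)$.

Some invariant section of a power of $A$ does not vanish at $z$, so $d(W)\ge0$. If $d(W)=0$, the limit is semistable, and hence lies in the orbit of $z$.

Choose a decomposition $V=U\oplus W$ of $z$ with $e\in U$, $W\subset V'$, $\deg W=0$ and $\dim U$ minimal. By the previous paragraph $U$ is stable. Let $F,F'$ now denote the flags of $W$. The subobject $F_t\cap F'^t$ has negative degree unless it is zero. The quotient $W/(F_t+F'^t)$ has positive degree unless it is zero. Hence $W=F_t\oplus F'^t$ for all $t$. So $W$ is the sum of the spaces $W_i=F_i\cap F'^{i-1}$, and $XW_i\subset F_{i-1}\cap F'^i=0$.
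\end{proof}

At a split point, let $u_i=u_i^++u_i^-$ and $u_i'=u_i'^++u_i'^-$ be the dimensions of the graded pieces of the two flags of $U$. Put $\s=\bigoplus\End W_i$ and $S_K=\prod GL(W_i^+)\times GL(W_i^-)$.

\begin{lem}\label{lem:normal}
Let $z$ be split. Its stabilizer in $K'$ is $S_K$, and the annihilator of the image of $d\Phi_z$ is $\s\cap\p'$. The $S_K$-module $\Nc=\ker d\Phi_z/\kk'\cdot z$ has class
$$\nu\,[\C]+\sum_i\alpha_i\big([W_i^+]+[W_i^-]^*\big)+\sum_i\beta_i\big([W_i^+]^*+[W_i^-]\big),$$
where $\nu=\half\sum_i(u_i-u_i^2+u_i'-u_i'^2)$ and
$$\alpha_i=\eta_{i-1}-u_i^--u_i'^+,\qquad\beta_i=1-\eta_{i-1}-u_i^+-u_i'^-.$$
This remains true if the degrees $1,\dots,r$ are replaced by any increasing real numbers.
\end{lem}

\begin{proof}
Let $\phi\in\g'$ be even or odd, preserve the flags and commute with $X$. We examine its components.

A non-zero component $U\to U$ would satisfy
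$$0<\deg\operatorname{im}\phi\le\deg(U/\ker\phi)<0.$$
The middle inequality holds because $\phi$ preserves the flags. A non-zero component $W_i\to U$ would have an image of degree $\le0$. A non-zero component $U\to W_i$ would define a quotient of $U$ of degree $\ge0$. Both contradict the stability of $U$. Components $W_i\to W_j$ vanish for $i\ne j$, because of the flags. So the stabilizer of $z$ in $\g'$ is $\s$. Applying this to $g-1$ shows that the stabilizer in $K'$ is $S_K$.

The Lagrangian $Z$ is a component of the fixed locus of the involution $-\theta$ of $T^*(\mathcal P\times\mathcal P')$. An element $\xi\in\p'$ annihilates the image of $d\Phi_z$ if and only if $\xi\cdot z$ is tangent to $Z$. The involution sends $\xi\cdot z$ to its opposite, so this means $\xi\cdot z=0$.

Consequently $[\Nc]=[T_zZ]-[\g'/\s]$. The class $[T_zZ]$ is the even part of \eqref{eq:tangent} plus the dual of its odd part. The terms $\Hom(W_i,W_j)$ with $i\ne j$ cancel. The trivial terms give $\nu$, because $\sum(u_i+u_i')=2\dim(U\cap V')+1$. The coefficient of $W_i^+$, and also of $(W_i^-)^*$, is
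$$u^+_{<i}+u'^+_{>i}+u^-_{>i}+u'^-_{<i}-\dim(U\cap V').$$
Since $\dim(U\cap V')=\sum u_j'^++\sum u_j^-$, this equals $\alpha_i$. The coefficient of $(W_i^+)^*$, and also of $W_i^-$, is the same expression with the signs exchanged. Since $\dim(U\cap V')=\sum u_j^+-1+\sum u_j'^-$, it equals $\beta_i$.
\end{proof}

\begin{coro}\label{coro:normal}
If $Z_0$ has a split point $z$, then {\bf S1} holds. In a nested cluster, $W_i$ has the dimension and signature of the smaller block. In a staggered cluster, $W_i$ has those of both blocks. With $\epsilon_i=(-1)^{\eta_{i-1}}$, we have
$$\Nc^*=\bigoplus_{i\ \mathrm{staggered}}W_i^{\epsilon_i}\oplus(W_i^{-\epsilon_i})^*.$$
The group $S_K$ acts on the fibre of $\LL\otimes A^k$ at $z$ by the character
$$\prod_{i\ \mathrm{staggered}}(\det W_i^{\epsilon_i})^{c_i-c_i'+\frac12}(\det W_i^{-\epsilon_i})^{c_i-c_i'-\frac12}.$$
\end{coro}

\begin{proof}
The module $\Nc$ is a true representation. Hence $\nu\ge0$, which forces $u_i,u_i'\le1$ and $\nu=0$. Moreover $\alpha_i,\beta_i\ge0$ whenever $W_i\ne0$.

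Enlarge $V'$ by a line killed by $X$, placed in the new degree $t+\half$. This gives a split point for larger groups. Lemma \ref{lem:normal}, applied to it, shows that $\eta_t\ge0$ and $1-\eta_t\ge0$. This is {\bf S1}.

We have $\alpha_i+\beta_i=1-u_i-u_i'$. In a nested cluster $u_i+u_i'=1$, so $\alpha_i=\beta_i=0$ if $W_i\neq0$. In a staggered cluster $u_i=u_i'\le1<a_i$, so $W_i\ne0$. It follows that $u_i=u_i'=0$, $\alpha_i=\eta_{i-1}$ and $\beta_i=1-\eta_{i-1}$. The character is read off from \eqref{eq:diff}.
\end{proof}

\subsection{Determinants}

Suppose that the data match. Fix $t$ and put $h=h_t$. Let $D_t$ be the determinant of the map
\begin{align*}
F_t&\to V/(F'^t+\C e)\oplus\C^h,& v&\mapsto\big(v,(e^*X^jv)_{0\le j<h}\big)&&\text{if }h\ge1,\\
F_t\oplus\C^{1-h}&\to V/F'^t,&(v,(y_j))&\mapsto v+\textstyle\sum_{j=0}^{-h}y_jX^je&&\text{if }h\le0.
\end{align*}
It is a $GL(V')$-invariant section of $(\det F_t)^{-1}\otimes\det(V'/F'^t)$, which is a homogeneous polynomial in $X\in\g$. So $D=\prod_{t=1}^{r-1}D_t$ is an invariant section of $A$.

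On $Z$ these maps are graded, if the $j$-th coordinate is given parity $(-1)^j$. By {\bf S1} their even and odd parts are square matrices. Hence $D_t=D_t^+D_t^-$ on $Z$.

\begin{lem}\label{lem:point}
There is a point of $Z_0$ at which no $D_t$ vanishes.
\end{lem}

\begin{proof}
Adding summands $W_i$ as in a split point does not affect the vanishing of the $D_t$. So we may assume that every cluster is a single point. Then $(h_t)$ is a path from $0$ to $1$ with steps $\pm1$, and {\bf S1} determines the signatures. We argue by induction on $r$, the case $r=1$ being trivial.

Passing to $V^*$, $e^*$, $X^t$ and the annihilators of the flags reverses the order of the clusters and replaces $h$ by $1-h$. It exchanges the two kinds of maps. The path contains a peak $(h,h+1,h)$ with $h\ge0$ or a valley $(h,h-1,h)$ with $h\le1$. By this symmetry we may assume that it contains such a peak.

Remove the peak and take a solution for the shorter path. Let $t$ be the index at which the peak was removed. We add to $V'$ a vector $w$ of parity $(-1)^h$, and we set $Xw=y$. The vector $y$ and an auxiliary vector $\tilde w$ are chosen as follows, using $D_t\ne0$.
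\begin{itemize}
\item If $h\ge1$, take $y\in F_t\cap(F'^t+\C e)$ with $e^*X^jy=\delta_{j,h-1}$ for $0\le j<h$. Put $\tilde w=w$.
\item If $h=0$, write the odd vector $Xe$ as $f-y$, with $f\in F_t$ and $y\in F'^t$. Put $\tilde w=w+e$.
\end{itemize}
In both cases $X$ is odd, $X\tilde w\in F_t$ and $X'w\in F'^t$. The new flags are given by the pairs
$$(F_j,\,F'^j+\C w)_{j\le t},\qquad(F_t+\C\tilde w,\,F'^t+\C w),\qquad(F_j+\C\tilde w,\,F'^j)_{j\ge t}.$$
They define a point of $Z_0$. For the first family the determinants are unchanged. For the last family the matrices are block triangular, with a new diagonal entry $1$. For the middle pair, $\tilde w$ is sent to the last basis vector of $\C^{h+1}$, and the remaining block is the old one.
\end{proof}

\subsection{Proof of Theorem \ref{theo:key}}\label{sec:proofkey}

By Corollary \ref{coro:spread} we may replace the data by $\dd_k,\dd_k'$ with $k$ large.

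Suppose that $m(\pi,\sigma)\ne0$. By Lemma \ref{lem:gr}, the bundle $\LL\otimes A^k$ has a non-zero invariant section on the scheme $Z_0^{ss}$. The support of this section contains a closed orbit $K'z$. The point $z$ is split, so {\bf S1} holds.

The leading term of the section along $K'z$ is a non-zero $S_K$-invariant in a quotient of $\operatorname{Sym}(\Nc^*)\otimes(\LL\otimes A^k)_z$. As $S_K$ is reductive, this tensor product itself has a non-zero invariant. Consider a staggered cluster and use Corollary \ref{coro:normal}.
\begin{itemize}
\item If $c_i-c_i'=\half$, the scalars of $GL(W_i^{\epsilon_i})$ act with weights $\ge\dim W_i^{\epsilon_i}$. So $W_i^{\epsilon_i}=0$.
\item If $c_i-c_i'=-\half$, the scalars of $GL(W_i^{-\epsilon_i})$ act with weights $\le-\dim W_i^{-\epsilon_i}$. So $W_i^{-\epsilon_i}=0$.
\end{itemize}
This is {\bf S2}.

Suppose now that the data match. The point of Lemma \ref{lem:point} is semistable, since $D$ does not vanish there. At a closed orbit of $Z_0^{ss}$ we have $\Nc=0$, so the scheme $Z_0$ coincides with the orbit in a neighbourhood of it. Every orbit closure contains a closed orbit. Hence $Z_0^{ss}$ is the reduced disjoint union of $N\ge1$ orbits, each isomorphic to $K'/S_K$.

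Since $Z_0^{ss}$ is smooth, the fibre of $\mathcal H_j$ is the $j$-th exterior power of the annihilator of the image of $d\Phi$. The group $S_K$ acts trivially on the fibre of $\LL\otimes A^k$. Therefore
$$H_j(\gr C)=\Big(\big(\wedge^j(\s\cap\p')\big)^{S_K}\Big)^{\oplus N}.$$
This vanishes for odd $j$, because $S_K$ contains an element acting by $-1$ on $\s\cap\p'$. So the spectral sequence degenerates. Taking $j=0$ gives $m(\pi,\sigma)=N$, and $N=1$ by Lemma A. Finally $(\wedge^j(\s\cap\p'))^{S_K}$ is dual to $H^j(\s,S\cap K';\C)$. \qed

\subsection{Proof of Theorem \ref{theo:singular}}\label{sec:proofsing}

The data match, so $e_i^\pm=e_i'^\pm$ by \eqref{eq:diff}. These numbers are integers. By \eqref{eq:gap}, the differences
$$n_t^\pm=e_{t+1}^\pm-e_t^\pm=c_{t+1}-c_t\mp\half(s_t+s_{t+1})$$
are non-negative. Formula \eqref{eq:L} shows that
$$f=\prod_{t,\pm}(D_t^\pm)^{n_t^\pm}$$
is a $K'$-invariant section of $\LL$ on $Z$.

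By construction $f$ lies in the image of $\operatorname{Sym}(\p)\otimes\Gamma(Q\times Q',\LL)$. Since $\Gamma(Q\times Q',\LL)$ is the lowest piece of $\Pi_0$, the section $f$ is the symbol of a vector $v\in\Pi_0$. Averaging, we may take $v$ invariant under $K'$.

Take $k$ large. The section $D^k$ is a $GL(V')$-invariant element of $\Gamma(\mathcal P\times\mathcal P',A^k)\otimes\operatorname{Sym}(\g)$. Symmetrization turns it into an invariant element $\sum_\alpha\gamma_\alpha\otimes u_\alpha$ with $u_\alpha\in U(\g)$. The operator
$$T:\Pi_0\to\Pi_k,\qquad Tw=\sum_\alpha\gamma_\alpha\cdot(u_\alpha w),$$
commutes with $\g'$ and $K'$. It multiplies symbols by $D^k$.

So $Tv$ has symbol $fD^k$, which does not vanish at the point of Lemma \ref{lem:point}. Hence this symbol is non-zero in $H_0(\gr C)$. By Section \ref{sec:proofkey} the spectral sequence of $\Pi_k$ degenerates, so $Tv$ is non-zero in the space $H_0(C)$ of coinvariants. Therefore $v$ is non-zero in the coinvariants of $\Pi_0$. Both factors of $\Pi_0$ are then non-zero, hence irreducible, and the multiplicity is $1$ by Lemma A. \qed

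\section{Appendix: proof of Lemma A}

We compare an algebraic upper bound with a lower bound given by meromorphic families, as van den Ban and Delorme did for symmetric spaces \cite{BD}. The families are those of open orbits; compare \cite{Fr}.

Let $\Pi=\pi\otimes\sigma^\vee$. We must show that every $(\g',K')$-invariant functional on $\Pi$ is continuous on $\Pi^\infty$. Let $\ell=\min(p+1,q)$ and $\ell'=\min(p,q)$ be the real ranks. Let $M\simeq GL_{n-\ell-\ell'}(\C)$ be the standard subgroup of $GL(V')$, embedded diagonally in $GL(V)\times GL(V')$.

Choose a finite-dimensional representation $E$ of $G\times G'$ such that $\Pi\otimes E^*$ has a non-zero spherical vector. We can take this vector to be an eigenvector of $U(\g\oplus\g')^{K\times K'}$. Kostant's theorem \cite{Kos} states that a spherical principal series $I_\nu$ with $\operatorname{Re}\nu$ dominant is the universal module generated by such an eigenvector. So $\Pi$ is a quotient of some $I_\nu\otimes E$. By the Casselman--Wallach theorem \cite{Wa}, it suffices to prove the continuity for $I_\nu\otimes E$. We show that this module has at most $\dim E^M$ independent invariant functionals, and at least $\dim E^M$ continuous ones.

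\medskip
\emph{Upper bound.} Let $f$ be the family of polynomials on $\p$ formed by $\tr X^{2j}$ for $1\le j\le\ell$ and $\tr X'^{2j}$ for $1\le j\le\ell'$. Filtering $I_\nu$ by degree, we see that the coinvariants of $I_\nu\otimes E$ have dimension at most
$$\dim\big(\C[\p]/(f)\otimes E\big)^{K'}.$$

We claim that $f$ is a regular sequence. If $f(X)=0$, then $X$ and $X'$ are nilpotent. So $e^*(u-X)^{-1}e=1/u$, that is, $e^*X^je=0$ for $j\ge1$. Let $k$ be maximal with $X^ke\ne0$. On the locus where $e,\dots,X^ke$ are independent, three independent sets of conditions are imposed:
\begin{itemize}
\item $e^*X^{2j}e=0$ for $2\le2j\le k$;
\item $X^{k+1}e=0$;
\item $X$ is nilpotent on the quotient of $V$ by these vectors.
\end{itemize}
The codimension of the last condition is the real rank for the quotient \cite{KR}. For $k=2j$ the total codimension is $j+q+\min(p-j,q-j)=q+\ell'$. For $k=2j+1$ it is $j+(p+1)+\min(p-j,q-j-1)=p+\ell$. Both are at least $\ell+\ell'$, which proves the claim.

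Thus $\C[\p]$ is free over $\C[f]$, and $\C[\p]/(f)$ is isomorphic as a $K'$-module to the ring of functions on a generic fibre of $f$. On such a fibre, $X'$ runs through a single semisimple orbit \cite{KR}. Fix $X'$. Then $X$ is determined by $v=Xe\in V^-$ and $\varphi=e^*X|_{V^-}$. The equations of the fibre prescribe non-zero values for $\varphi$ on the components of $v$ in the $\ell$ eigenspaces of $X'^2|_{V^-}$. The centralizer $(\C^\times)^{\ell'}\times GL(\ker X')$ acts transitively on these pairs $(v,\varphi)$, with stabilizer conjugate to $M$. The upper bound is therefore $\dim E^M$.

\medskip
\emph{Lower bound.} Let $P$ be a minimal parabolic subgroup of $G\times G'$. A complex point of $(G\times G')/P$ is a pair of partial flags, with middle steps $L\subset L^\dagger$ in $V$ and $L'\subset L'^\dagger$ in $V'$. Generically
$$V=(L^\dagger\cap L'^\dagger)\oplus(L+L'+\C e),$$
and the two flags induce full flags on the second summand and on its intersection with $V'$. The group $GL_d$ acts freely on an open orbit in the variety of pairs of full flags of $\C^{d+1}$ and $\C^d$. So $GL(V')$ has an open orbit with stabilizer $M$.

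This orbit is affine. Its complement is therefore the zero set of a semi-invariant section $\Delta$ of a line bundle. On real points $|\Delta|^2$ is $G'$-invariant, and it belongs to a spherical line bundle, of parameter $\nu_1$ say.

Let $\Omega=G'/M_{\mathbb R}$ be a real open orbit, and let $\varphi\in(E^*)^M$. Consider the functional
$$w\otimes v\longmapsto\int_{G'/M_{\mathbb R}}w(h)\,\langle h\varphi,v\rangle\,dh\qquad\text{on }I^\infty_{\nu+s\nu_1}\otimes E.$$
In the compact picture, it is the integral of $w$ over $\Omega$ against $|\Delta|^{2s}$ times a fixed density. That density is a product of complex powers of rational functions that are positive on $\Omega$, and of a rational function that is regular on $\Omega$. So the integral converges for large $\operatorname{Re}s$, and it extends meromorphically in $s$ \cite{At}.

We obtain $\dim E^M$ meromorphic families of continuous invariant functionals. They are independent for generic $s$, as one sees by restricting to $\Omega$. In their span over the meromorphic germs at $s=0$, the holomorphic families form a free module of rank $\dim E^M$. The values at $s=0$ of a basis of this module are independent continuous invariant functionals on $I_\nu^\infty\otimes E$. \qed

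\end{document}
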